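# Points of bounded height on the moduli space of stable pointed rational curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Batyrev–Manin conjecture over $\mathbf Q$ for $\overline M_{0,n}$ with its log canonical polarisation $K+D$, for every $n\ge5$. More generally, we treat every big class $K+cD$ with $c\le1$. The proof applies a hyperbola method to the $n$ forgetful maps. The leading constant is the one predicted by Peyre and by Batyrev and Tschinkel.

## 1. Introduction

Fix $n\ge5$ and let $X=\overline M_{0,n}$ be the moduli space of stable curves of genus $0$ with $n$ marked points. It is smooth and projective of dimension $n-3$. Its open part $U=M_{0,n}$ parametrises $n$-tuples of distinct points of $\mathbf P^1$ modulo $\mathrm{PGL}_2$. The boundary $D=X\setminus U$ is the union of divisors $D_S=D_{S^c}$, where $S\subset\{1,\dots,n\}$ and $2\le|S|\le n-2$. These generate $\operatorname{Pic}X$, and the canonical class is represented by
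$$K=\sum_S\Big(\frac{|S|(n-|S|)}{n-1}-2\Big)D_S .$$
The class $-K$ is not big for $n\ge7$, whereas $K+D$ is very ample [KM, KT].

Let $H$ be the height given by an adelic metric on $K+cD$, where $c$ is rational and $2/(n-1)<c\le1$. Our aim is to estimate
$$\mathcal N(B)=\#\{x\in U(\mathbf Q):H(x)\le B\}.$$
We show (Theorem 6.3) that the conjecture of Batyrev and Manin [BM] holds:
$$\mathcal N(B)\sim C_H\,B^a(\log B)^{n-1},\qquad a=\frac2{(n-1)c-2},$$
where $C_H$ is the constant of [Pe, BT]. For example, $a=2/(n-3)$ when $c=1$. In that case, by [KT], one may take
$$H(z_1,\dots,z_n)=\prod_{m=4}^nH_{\mathbf P^{m-3}}\Big(\frac{z_2-z_1}{z_m-z_2}:\dots:\frac{z_{m-1}-z_1}{z_m-z_{m-1}}\Big).$$

For $n=5$, $X$ is the split quintic del Pezzo surface, and the result is due to de la Bretèche [B1]; see also [Br, BD]. De la Bretèche also treated the Segre cubic [B2], which corresponds to a non-ample class on $\overline M_{0,6}$. We know of no earlier asymptotic formula for an ample class with $n\ge6$. The usual methods do not apply directly, since $\operatorname{Aut}X$ is finite [BMe] and the Cox ring is not finitely generated for $n\ge10$ [CT, HKL]. We do not treat all ample classes, and we obtain no explicit error term.

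Call $D_S$ *deep* if $3\le|S|\le n-3$. Away from the deep divisors, our problem is a lattice point count. The difficulty is that an ample height drops when three or more marked points are congruent modulo a large integer. Such configurations must be bounded without losing even a power of $\log B$.

Section 2 describes the heights. In Section 3 we show that forgetting a suitable marked point lowers the height by a power, and we compute the height along the fibres. Section 4 deduces, by induction on $n$, a weighted upper bound of the correct order. Splitting the count between several fibrations is a form of the hyperbola method [BB], used for del Pezzo surfaces in [BBr]. Section 5 proves the asymptotic formula away from the deep divisors, using Ekedahl's sieve [E]. Section 6 combines these results and identifies the constant.

## 2. Preliminaries

### 2.1. Notation and first properties

In Sections 2.1–2.3 we also allow $n=4$. Sums over boundary divisors count each partition $\{S,S^c\}$ once. Implied constants may depend on $n$. For a place $v$ of $\mathbf Q$, the symbol $O_v(1)$ denotes a quantity that is bounded if $v=\infty$ and zero otherwise. We write $\sigma_0$ for the divisor function.

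We use Knudsen's smooth model of $X$ over $\mathbf Z$, on which $D$ has relative normal crossings [Kn]. The boundary divisors through a point correspond to the inner edges of a *stable tree*, whose leaves are $1,\dots,n$ and whose other vertices have valence at least $3$. Any family of subsets that are pairwise nested or disjoint defines such a tree. The map $\pi_i:\overline M_{0,n}\to\overline M_{0,n-1}$ forgetting the $i$th point satisfies $\pi_i^*D_S=D_S+D_{S\cup\{i\}}$.

Put
$$A_n(s)=\frac{2(s-1)(n-s-1)}{(n-1)(n-3)},\qquad \Lambda_n=\sum_SA_n(|S|)D_S=\frac2{n-3}(K+D).$$
All coefficients of $\Lambda_n$ are positive, and
$$K+\Lambda_n=\sum_S\frac{(|S|-2)(n-|S|-2)}{n-3}\,D_S. \tag{1}$$

**Lemma 2.1.** *Given a stable tree and a partition $\{S,S^c\}$, there are distinct $j,k\in S$ and distinct $l,m\notin S$ such that any edge separating $\{j,k\}$ from $\{l,m\}$ induces the partition $\{S,S^c\}$.*

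*Proof.* If an edge induces the partition, choose $j,k$ in different branches at one end of it, and $l,m$ in different branches at the other. Otherwise the subtrees spanned by $S$ and $S^c$ share a vertex. Choose the paths from $j$ to $k$ and from $l$ to $m$ through this vertex. ∎

### 2.2. Heights and measures

Let $x=(z_1,\dots,z_n)\in U(\mathbf Q_v)$. Choose vectors representing the $z_j$, and write $[jk]$ for their determinants. Following Buneman's formula for edge lengths in a tree [Bu], set
$$\lambda_{S,v}(x)=\min_{\substack{j\ne k\in S\\ l\ne m\notin S}}\log^+\left|\frac{[jl][km]}{[jk][lm]}\right|_v. \tag{2}$$

**Lemma 2.2.** *The $\lambda_{S,v}$ are Weil functions for $D_S$. At finite places they are those given by the integral model.*

*Proof.* Each term of (2) is the standard Weil function for the pull-back of a boundary point of $\overline M_{0,4}$. This pull-back is the sum of the $D_T$ for which $T$ separates $\{j,k\}$ from $\{l,m\}$, so it contains $D_S$. By Lemma 2.1, near any point of the model one of these pull-backs coincides with $D_S$. ∎

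We define $\lambda_{L,v}$ by linearity for any real combination $L$ of the $D_S$, and write $\lambda_v=\lambda_{D,v}$. For $x\in U(\mathbf Q)$ put $h_S=\sum_v\lambda_{S,v}\ge0$ and
$$h=\sum_SA_n(|S|)h_S,\qquad H_0=e^h,\qquad g=\sum_{D_S\text{ deep}}h_S,\qquad M=\prod_pe^{\lambda_p}\in\mathbf N.$$
Then $g+\lambda_\infty+\log M\ll h$.

Call a height $H=\prod_vH_v$ *admissible* if $H_v=\varphi_v\exp(\lambda_{L,v})$, where:

- $L-\Lambda_n$ is a non-negative combination of deep divisors;
- each $\varphi_v$ is positive and continuous on $X(\mathbf Q_v)$, and $\varphi_v=1$ for almost all $v$.

Such a height satisfies $H\gg H_0$.

Write points of $U$ as $(\infty,w_2,\dots,w_n)$ with $w_2=0$ and $w_3=1$. The pluricanonical form
$$(dw_4\wedge\dots\wedge dw_n)^{\otimes(n-1)}\prod_{2\le j<k\le n}(w_j-w_k)^{-2}$$
has divisor $(n-1)K$ on the integral model. It is therefore independent of the numbering, up to sign. To an admissible height we attach the measures
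$$d\tau_v=\frac{dw_4\cdots dw_n}{H_v\prod_{2\le j<k\le n}|w_j-w_k|_v^{2/(n-1)}}. \tag{3}$$

### 2.3. Frames and clusters

A *frame* is a family of matrices $G_v\in\mathrm{GL}_2(\mathbf Q_v)$ with $G_p\in\mathrm{GL}_2(\mathbf Z_p)$ for almost all $p$. Let $\|\mathbf u\|_v$ be the norm of $G_v\mathbf u$, taken to be Euclidean at $\infty$ and the maximum norm elsewhere. For $z,z'\in\mathbf P^1(\mathbf Q)$ represented by $\mathbf u,\mathbf u'$, put
$$\delta_v(z,z')=\frac{|\det(G_v\mathbf u,G_v\mathbf u')|_v}{\|\mathbf u\|_v\|\mathbf u'\|_v},\qquad \xi(z)=\sum_v\log\frac{\|\mathbf u\|_v}{|\det G_v|_v^{1/2}}.$$
For $z\ne z'$, the product formula gives
$$-\sum_v\log\delta_v(z,z')=\xi(z)+\xi(z'). \tag{4}$$

**Lemma 2.3.** *For each $v$ choose a closed $\delta_v$-ball of radius $r_v\le1$, where $r_p$ is a power of $p$ and $r_p=1$ for almost all $p$. The number of $z\in\mathbf P^1(\mathbf Q)$ that lie in all these balls and satisfy $e^{2\xi(z)}\le Z$ is $O(1+Z\prod_vr_v)$, uniformly in the frame.*

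*Proof.* The lattice $\Gamma=\{\mathbf u\in\mathbf Q^2:\|\mathbf u\|_p\le1\text{ for all }p\}$ has covolume $C=\prod_p|\det G_p|_p$. Represent $z$ by a primitive vector of $\Gamma$. This vector lies in a fixed sublattice of index $\prod_pr_p^{-1}$, and in a fixed symmetric parallelogram of area $4r_\infty ZC$. If the points of the sublattice in the parallelogram are collinear, there is at most one $z$. Otherwise their number is $O(\text{area}/\text{covolume})$. ∎

A frame is *adapted* to $x=(z_1,\dots,z_n)$ if each $G_v$ sends three of the $z_j$ to $\infty,0,1$. The triple may depend on $v$. Given an adapted frame, we define ultrametrics $d_v$ on $\{1,\dots,n\}$ as follows.

At a prime put $d_p(j,k)=\delta_p(z_j,z_k)$. At $\infty$, let $\delta'(j,k)$ be the minimum, over chains of marked points from $z_j$ to $z_k$, of the longest $\delta_\infty$-step. Put $d_\infty=\min(1,2n\delta')$. Since $\delta_\infty/n\le\delta'\le\delta_\infty$, we have $\log d_v=\log\delta_v+O_v(1)$ at every place. The three chosen points are at mutual $d_v$-distance $1$.

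For $|T|\ge2$, let $\mu_v(T)$ be the $dr/r$-measure of the set of $r\in(0,1]$ for which $T$ is a class of the equivalence relation $d_v<r$. We call $T$ a *cluster* if $\mu_v(T)>0$. Clusters are nested or disjoint, and each contains at most one point of the chosen triple. Moreover,
$$-\log d_v(j,k)=\sum_{T\supset\{j,k\}}\mu_v(T). \tag{5}$$

**Lemma 2.4.** *We have $\lambda_{S,v}(x)=\mu_v(S)+\mu_v(S^c)+O_v(1)$, and*
$$h(x)=2\sum_j\xi(z_j)-\sum_v\sum_T\frac{(|T|-1)(|T|-2)}{n-3}\,\mu_v(T)+O(1). \tag{6}$$

*Proof.* By (5), the logarithm of the absolute value in (2) is
$$\sum_T\mu_v(T)\big(\mathbf 1_T(j)-\mathbf 1_T(m)\big)\big(\mathbf 1_T(k)-\mathbf 1_T(l)\big)+O_v(1).$$
The coefficient of $\mu_v(T)$ is $1$ if $T$ separates $\{j,k\}$ from $\{l,m\}$. It is $-1$ if $T$ separates $\{j,l\}$ from $\{k,m\}$, and $0$ otherwise. The two signs cannot both occur among clusters, so Lemma 2.1 gives the first assertion.

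It follows that $h(x)=\sum_{v,T}A_n(|T|)\mu_v(T)+O(1)$. Summing (4) and (5) over all pairs gives
$$(n-1)\sum_j\xi(z_j)=\sum_{v,T}\binom{|T|}2\mu_v(T)+O(1).$$
Now (6) follows from the identity $\frac{s(s-1)}{n-1}-A_n(s)=\frac{(s-1)(s-2)}{n-3}$. ∎

The proof applies to any ultrametrics $d_v\le1$ that satisfy $\log d_v=\log\delta_v+O_v(1)$ and have three points at mutual distance $1$.

## 3. First step

From now on $n\ge5$. We compare the height of a point with the heights of its images under the forgetful maps. Put $\theta=1-(n-2)^{-2}$.

**Lemma 3.1.** *For every $x\in U(\mathbf Q)$ there is an $i$ with $H_0(\pi_ix)\ll H_0(x)^\theta$.*

*Proof.* Let $s=|S|$ and $P=(s-1)(n-s-1)\le(n-2)^2/4$. The coefficient of $D_S$ in $\sum_i\pi_i^*\Lambda_{n-1}$ is
$$sA_{n-1}(s-1)+(n-s)A_{n-1}(n-s-1)=\frac{2(P-1)}{n-4}.$$
Its ratio to $nA_n(s)$ is
$$\Big(1-\frac1P\Big)\frac{(n-1)(n-3)}{n(n-4)}\le\frac{(n-1)(n-3)}{(n-2)^2}=\theta.$$
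Since $h_S\ge0$, functoriality of heights gives $\sum_ih(\pi_ix)\le n\theta h(x)+O(1)$. ∎

Fix $i$ and $y=(z_j)_{j\ne i}\in M_{0,n-1}(\mathbf Q)$, and choose a frame adapted to $y$. When $n\ge6$ we require in addition that, at each $v$,
$$\lambda_{\{j,k\},v}(y)=O_v(1)\quad\text{for every pair }\{j,k\}\text{ in the chosen triple.} \tag{7}$$
This can be arranged. By Lemma 2.4, the pairs violating (7) are disjoint if the implied constant is large enough. Among $n-1\ge5$ indices there are then three containing no such pair. At the primes $p\nmid M(y)$ we use a single rational matrix.

For $x\in U(\mathbf Q)$ above $y$, let $\varepsilon_v\le\rho_v$ be the two smallest of the distances $\delta_v(z_i,z_j)$, $j\ne i$, counted with multiplicity. Put $\gamma=2/((n-3)(n-4))$.

**Lemma 3.2.** *We have*
$$\lambda_v(x)=\lambda_v(y)+\log(\rho_v/\varepsilon_v)+O_v(1),\qquad -\log\rho_v\le\lambda_v(y)+O_v(1), \tag{8}$$
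$$e^{2\xi(z_i)}\prod_v\rho_v\ll\frac{H_0(x)}{H_0(y)}\,e^{-\gamma g(x)}. \tag{9}$$
*If $n\ge6$, then also*
$$g(x)\ge-\sum_v\log\rho_v-O(1). \tag{10}$$

*Proof.* The frame is adapted to $x$. Apply Lemma 2.4 to $x$, and to $y$ with the restricted ultrametrics. A set $T\not\ni i$ then has weight $\mu_v(T)+\mu_v(T\cup\{i\})$ for $y$. Up to $O_v(1)$,
$$-\log\rho_v=\sum_{T\ni i,\ |T|\ge3}\mu_v(T),\qquad \log(\rho_v/\varepsilon_v)=\sum_{T\ni i,\ |T|=2}\mu_v(T). \tag{11}$$
This proves (8).

Subtract the two instances of (6). In $h(x)-h(y)-2\xi(z_i)$, the coefficient of $\mu_v(T)$ is
$$\frac{(m-1)(m-2)}{(n-3)(n-4)}-\mathbf 1_T(i),$$
where $m$ is the size of whichever of $T,T^c$ omits $i$. This vanishes when $|T|=2$. The fraction is non-negative, and it is at least $\gamma$ when $D_T$ is deep. Together with (11), this gives
$$h(x)-h(y)\ge2\xi(z_i)+\sum_v\log\rho_v+\gamma g(x)-O(1),$$
which is (9).

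Finally, let $n\ge6$. Every term in the first sum of (11) is deep unless $|T|=n-2$. For a cluster of that size, $T^c$ is a pair in the chosen triple, so $\mu_v(T)=O_v(1)$ by (7). This proves (10). ∎

## 4. Second step

We now prove an upper bound of the correct order. To make the induction work, we include the weights
$$W_\eta(x)=(1+\lambda_\infty(x))\prod_{p\mid M(x)}(1+p^{-\eta})\qquad(\eta>0).$$
In this section $B\ge2$, and implied constants may depend on $\eta$.

### 4.1. The sum over a fibre

**Lemma 4.1.** *Suppose that $H_0(y)\ll B^\theta$. Put $V=B/H_0(y)$ and*
$$\mathcal S(y)=\sum_{\substack{x\in U(\mathbf Q),\ \pi_ix=y\\H_0(x)\le B}}(1+g(x))W_\eta(x).$$
*If $n\ge6$, then $\mathcal S(y)\ll VW_{\eta'}(y)$ for some $\eta'=\eta'(n,\eta)>0$. If $n=5$, then*
$$\mathcal S(y)\ll VW_\eta(y)(1+\lambda_\infty(y))\,\sigma_0(M(y)).$$

*Proof.* Attach to $x$ the integers
$$f=\prod_p\rho_p^{-1},\qquad r=\lfloor-\log\rho_\infty\rfloor,\qquad r'=\lfloor\log(\rho_\infty/\varepsilon_\infty)\rfloor,\qquad u=\lfloor g(x)\rfloor.$$
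By (8), we have $f\mid M(y)$ and $r\le\lambda_\infty(y)+O(1)$. Also $r,r',u\ll\log B$ and $M(x)\le B^{O(1)}$.

Let $\epsilon=(1-\theta)/5$. By (8) and the divisor bound,
$$W_\eta(x)\ll W_\eta(y)(1+r')\sum_qq^{-\eta},$$
where $q\le B^\epsilon$ runs over the squarefree divisors of $M(x)$ that are coprime to $M(y)$. Indeed, the omitted divisors contribute at most $\sigma_0(M(x))B^{-\epsilon\eta}\ll1$. For $p\mid q$ we have $\varepsilon_p\le1/p$.

Fix $f,q,r,r',u$. The point $z_i$ lies in a ball around a marked point of $y$ at each place dividing $fq\infty$. The radius is $|fq|_p$ at $p$ and $e^{-r-r'}$ at $\infty$. There are $O(n^{\omega(q)}b(f))$ choices of these balls, where $b(f)=n^{\omega(f)}$ and $\omega$ counts distinct prime factors.

For $n=5$ we may take $b(f)=1$. The ball at $p\mid f$ contains two of the four marked points, so it must contain the one outside the chosen triple.

By (9) and Lemma 2.3, each choice of balls contains $O(1+Ve^{-\gamma u-r'}/q)$ of our points. Hence
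$$\mathcal S(y)\ll W_\eta(y)\sum_{f,q,r,r',u}b(f)\,\frac{n^{\omega(q)}}{q^\eta}(1+r')(1+u)\Big(1+\frac{Ve^{-\gamma u-r'}}q\Big).$$
The term $1$ in the last bracket contributes $O(B^{4\epsilon})$ to the sum, which is $O(V)$. For the other term, the sums over $q$ and $r'$ converge.

If $n=5$, then $u=0$, and summing over $f$ and $r$ gives the result. If $n\ge6$, then $u\ge\log f+r-O(1)$ by (10), so the sum over $u$ is $O((fe^r)^{-\gamma/2})$. The sum over $r$ now converges, and
$$\sum_{f\mid M(y)}n^{\omega(f)}f^{-\gamma/2}\le\prod_{p\mid M(y)}\big(1+O(p^{-\gamma/2})\big).$$
Any positive $\eta'<\min(\eta,\gamma/2)$ will do. ∎

### 4.2. The induction

**Lemma 4.2.** *For $Z\ge2$,*
$$\sum_{\substack{y\in M_{0,4}(\mathbf Q)\\H_0(y)\le Z}}W_\eta(y)(1+\lambda_\infty(y))\,\sigma_0(M(y))\ll Z(\log Z)^3.$$

*Proof.* The point $y$ corresponds to non-zero coprime integers with $a_1+a_2+a_3=0$. We have
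$$M(y)=|a_1a_2a_3|,\qquad H_0(y)\asymp\max|a_j|^2,\qquad \lambda_\infty(y)=\log\frac{\max|a_j|}{\min|a_j|}+O(1).$$
Consider the range $\max|a_j|\asymp A$, $\min|a_j|\asymp Ae^{-r}$, where $A\ge2$ and $0\le r\ll\log A$.

Bound $\sigma_0(|a_j|)$ by twice the number of divisors $m_j\ll A^{1/2}$ of $a_j$. As before, bound the product over primes in $W_\eta$ by a constant times $\sum q^{-\eta}$. Here $q=q_1q_2q_3\le A^{1/4}$ is squarefree and $q_j\mid a_j$.

The conditions $\operatorname{lcm}(m_j,q_j)\mid a_j$ have pairwise coprime moduli, so they define a lattice of index $J=\prod_j\operatorname{lcm}(m_j,q_j)$. As in Lemma 2.3, it has $O(1+A^2e^{-r}/J)$ coprime points in our range. Moreover,
$$\sum_{m\ll A^{1/2}}\frac1{\operatorname{lcm}(m,q_j)}\ll\frac{\sigma_0(q_j)}{q_j}\log A.$$
The range therefore contributes $O\big((1+r)^2(A^{15/8}+A^2e^{-r}\log^3A)\big)$. Sum over $r$ and over dyadic $A\ll Z^{1/2}$. ∎

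**Proposition 4.3.** *For every $n\ge5$ and $\eta>0$,*
$$\sum_{\substack{x\in U(\mathbf Q)\\H_0(x)\le B}}(1+g(x))W_\eta(x)\ll B(\log B)^{n-1}.$$

*Proof.* By Lemma 3.1, it suffices to sum $\mathcal S(y)$ over $i$ and over the $y$ with $H_0(y)\ll B^\theta$. Lemma 4.1 bounds $\mathcal S(y)$ by $B/H_0(y)$ times a weight. The sum of this weight over $H_0(y)\le Z$ is $O(Z(\log Z)^{n-2})$, by Lemma 4.2 if $n=5$ and by induction if $n\ge6$. Partial summation completes the proof. ∎

## 5. Third step

Let $H$ be admissible, and let $Y$ be the complement of the deep divisors in the integral model. It is the quotient by $\mathrm{PGL}_2$ of the open subset of $(\mathbf P^1)^n$ on which no three coordinates coincide.

Let $\Omega=\prod_v\Omega_v$, where $\Omega_\infty\subset U(\mathbf R)$ is compact and semialgebraic, each $\Omega_p\subset Y(\mathbf Q_p)$ is compact and open, and $\Omega_p=Y(\mathbf Z_p)$ for almost all $p$. Implied constants may now depend on $H$ and $\Omega$. Put
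$$\tau(\Omega)=\tau_\infty(\Omega_\infty)\prod_p\Big(1-\frac1p\Big)^n\tau_p(\Omega_p),\qquad \alpha_n=\frac1{2^{n-2}(n-2)\,(n-2)!}.$$

### 5.1. Parametrisation

Place the first point at $\infty$. Let $\widetilde Y\subset(\mathbf P^1)^{n-1}$ consist of the $z=(z_2,\dots,z_n)$ such that no three of $\infty,z_2,\dots,z_n$ coincide. The map $\widetilde Y\to Y$ is a torsor under the affine group $\mathrm{Aff}$. It has local sections, obtained by sending two of the points to $0$ and $1$.

We can therefore choose compact open sets $\widetilde\Omega_p\subset\widetilde Y(\mathbf Q_p)$ mapping onto $\Omega_p$, with each fibre a single $\mathrm{Aff}(\mathbf Z_p)$-orbit. For almost all $p$ we take $\widetilde\Omega_p=\widetilde Y(\mathbf Z_p)$.

The group of finite adelic points of $\mathrm{Aff}$ is $\mathrm{Aff}(\widehat{\mathbf Z})\mathrm{Aff}(\mathbf Q)$. So every $x\in U(\mathbf Q)\cap\Omega$ has a rational lift $z$ lying in all the $\widetilde\Omega_p$, unique up to $z\mapsto\pm z+m$ with $m\in\mathbf Z$. We fix the lift by writing
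$$z_j=u+tw_j=\frac{a_j}{b_j},\qquad 0\le u<1,\quad t>0,\quad b_j\ge1,\quad\gcd(a_j,b_j)=1.$$
Here $w_2=0$, $w_3=1$ and $w\in\Omega_\infty$.

Define
$$N_v(z)=H_v(x)\prod_{2\le j<k\le n}|z_j-z_k|_v^{2/(n-1)},\qquad \nu_p(z)=N_p(z)\prod_{j\ge2}\max(1,|z_j|_p)^{-2}.$$
The coefficient of $D_{\{j,k\}}$ in $L$ is $2/(n-1)$, so $\nu_p$ extends to a positive continuous function on $\widetilde\Omega_p$. On $\widetilde Y(\mathbf Z_p)$, the quantity $e^{-\lambda_{\{j,k\},p}}$ is the standard chordal distance between $z_j$ and $z_k$. Hence $\nu_p=1$ for almost all $p$.

Since $N_v(u+tw)=|t|_v^{n-2}N_v(w)$, the product formula gives
$$H(x)=N_\infty(w)\,t^{n-2}\prod_{j\ge2}b_j^2\prod_p\nu_p(z). \tag{12}$$

Introduce coordinates $\boldsymbol\zeta\in\mathbf R^n$ by $t=e^{-2\zeta_1}$ and $b_j=e^{\zeta_1+\zeta_j}$. Put $\ell(\boldsymbol\zeta)=2\sum_j\zeta_j$. Then
$$t^{n-2}\prod_{j\ge2}b_j^2=e^{\ell(\boldsymbol\zeta)},\qquad b_jt=e^{\zeta_j-\zeta_1}.$$
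Set $(a_1,b_1)=(1,0)$. By compactness,
$$h_{\{j,k\}}(x)=\log|a_jb_k-a_kb_j|+O(1)=\zeta_j+\zeta_k+O(1). \tag{13}$$
In particular, placing another point at $\infty$ changes $\boldsymbol\zeta$ only by $O(1)$.

### 5.2. Local densities

**Lemma 5.1.** *Integrate $\nu_p^{-1}$ over the tuples of primitive pairs $(a_j,b_j)\in\mathbf Z_p^2$, $2\le j\le n$, with $z\in\widetilde\Omega_p$. The result is $(1-1/p)^n\tau_p(\Omega_p)$.*

*Proof.* Haar measure on primitive pairs has image $(1-1/p)\max(1,|z|_p)^{-2}dz$ on $\mathbf P^1(\mathbf Q_p)$. The integral is thus $(1-1/p)^{n-1}\int_{\widetilde\Omega_p}dz/N_p(z)$. By (3),
$$\frac{dz}{N_p(z)}=du\,\frac{dt}{|t|_p}\,d\tau_p(w).$$
An $\mathrm{Aff}(\mathbf Z_p)$-orbit has $du\,dt/|t|_p$-measure $1-1/p$. ∎

### 5.3. The asymptotic formula

**Proposition 5.2.** *As $B\to\infty$,*
$$\#\{x\in U(\mathbf Q)\cap\Omega:H(x)\le B\}=(\alpha_n\tau(\Omega)+o(1))\,B(\log B)^{n-1}.$$

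*Proof.* For a fixed $c_0>0$, let $\mathcal N_1$ count those points that also satisfy $b_jt\ge c_0$ for all $j\ge2$. Define $\mathcal N_i$ in the same way, with the $i$th point at $\infty$. By (13), each point is counted by at least one $\mathcal N_i$ if $c_0$ is small, and by at most one if $c_0$ is large. It therefore suffices to prove, for every $c_0$, that
$$\mathcal N_1=\Big(\frac{\alpha_n}n\tau(\Omega)+o(1)\Big)B(\log B)^{n-1}. \tag{14}$$
For the points counted, $\boldsymbol\zeta$ lies within $O(1)$ of the cone
$$\mathcal C_1=\{\boldsymbol\zeta:\zeta_j\ge|\zeta_1|\text{ for }j\ge2\},$$
on which $\ell(\boldsymbol\zeta)\asymp\max_j|\zeta_j|$.

*The walls.* Restrict $\boldsymbol\zeta$ to a unit cube, so that $b_j\asymp B_j\gg1$ and $t\asymp t_0$, with $B_jt_0\gg1$. Choose the variables in the order $b_2,\dots,b_n,a_2,\dots,a_n$. Given the preceding variables, they lie in intervals of lengths of order
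$$B_2,\dots,B_n,\ B_2,\ B_3t_0,\dots,B_nt_0. \tag{15}$$
So the cube contributes $O(e^{\ell(\boldsymbol\zeta)})$.

Fix a small $\delta>0$. For each integer $k\le\log B+O(1)$, there are $O(\delta(\log B)^{n-1})$ relevant cubes with $\ell=k+O(1)$ on which some $b_j$ or $b_jt$ is less than $B^\delta$. Together these cubes contribute $O(\delta B(\log B)^{n-1})$. We may thus assume that
$$b_j\ge B^\delta,\qquad b_jt\ge B^\delta\qquad(2\le j\le n). \tag{16}$$

*Large primes.* Let $P$ be large. If the local conditions fail at a prime $p>P$, one of the following holds:

- $p\mid b_j$ and $p\mid a_j$ for some $j$;
- $p\mid b_j$ and $p\mid b_k$ for some $2\le j<k$;
- $p\nmid b_jb_kb_l$ and $z_j\equiv z_k\equiv z_l\pmod p$ for some $2\le j<k<l$.

In each case two variables are each confined to one class modulo $p$, once the preceding variables are fixed. For $p\le B^\delta$, this affects a proportion $O(p^{-2})$ of the choices in (15).

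For $p>B^\delta$, the first congruence says that $p$ divides a non-zero integer of size $B^{O(1)}$, namely $b_j$ or $a_jb_k-a_kb_j$. This leaves $O_\delta(1)$ primes, and the second congruence saves a factor $B^{-\delta}$. Ignoring the primes $p>P$ therefore causes an error $O((P^{-1}+o(1))B(\log B)^{n-1})$.

*The lattice count.* Approximating from above and below, we may assume that $\nu_p$ is locally constant for $p\le P$. The remaining local conditions, and the value $\nu=\prod_{p\le P}\nu_p$, then depend only on the class of $(a,b)$ modulo a fixed integer $Q$.

Cut the ranges of $\log t$, $\log b_j$ and $w_j$ into intervals of a small fixed length $\epsilon$. In each resulting cell, every variable in turn runs through an interval whose length is $\gg_\epsilon B^\delta$ and is constant up to a factor $1+O(\epsilon)$. The number of points of the cell in a given class is thus $(1+O(\epsilon)+o(1))Q^{2-2n}$ times its volume.

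Let $\epsilon\to0$. Since $N_\infty$ is continuous and $\Omega_\infty$ is Jordan measurable, we may replace the count in each class by $Q^{2-2n}$ times the volume of the region.

The volume element is
$$da\,db=2e^{\ell(\boldsymbol\zeta)}\,d\boldsymbol\zeta\,du\,dw=2N_\infty(w)e^{\ell(\boldsymbol\zeta)}\,d\boldsymbol\zeta\,du\,d\tau_\infty(w).$$
By (12), the height condition is $N_\infty(w)e^{\ell(\boldsymbol\zeta)}\le B/\nu$. The region cut out by this and (16) has volume
$$\Big(\frac{2\tau_\infty(\Omega_\infty)}{(n-1)!}\int_{\mathcal C_1}e^{-\ell}\,d\boldsymbol\zeta+O(\delta)+o(1)\Big)\frac B\nu(\log B)^{n-1}.$$
Here
$$\frac2{(n-1)!}\int_{\mathcal C_1}e^{-\ell}\,d\boldsymbol\zeta=\frac{2^{2-n}}{(n-1)!}\Big(\frac1{2n}+\frac1{2(n-2)}\Big)=\frac{\alpha_n}n. \tag{17}$$

By Lemma 5.1, the sum of $Q^{2-2n}/\nu$ over the permitted classes is $\prod_{p\le P}(1-1/p)^n\tau_p(\Omega_p)$. The three cases listed above show that these factors are $1+O(p^{-2})$. Letting $B\to\infty$, then $P\to\infty$ and $\delta\to0$, we obtain (14). ∎

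## 6. Conclusion and interpretation of the constants

### 6.1. The Tamagawa number

Let $H$ be admissible and put $E=K+L$. By (1), $E$ is effective and its support is exactly the union of the deep divisors. The measure $\tau_v$ is $\varphi_v^{-1}e^{-\lambda_{E,v}}$ times Peyre's local measure on $X$ for the metric given by $\lambda_{K,v}$. This is the measure used in [BT]. Set
$$\tau_H=\tau_\infty(X(\mathbf R))\prod_p\Big(1-\frac1p\Big)^n\tau_p(X(\mathbf Q_p)).$$

**Lemma 6.1.** *This product converges absolutely, and $\tau_H>0$.*

*Proof.* Every factor is finite and positive, and we have seen that $(1-1/p)^n\tau_p(Y(\mathbf Z_p))=1+O(p^{-2})$. The complement of $Y(\mathbf Z_p)$ consists of $O(p^{n-4})$ residue classes, each of Peyre measure $p^{3-n}$. On these classes $e^{-\lambda_{E,p}}\le p^{-1/(n-3)}$, by (1). So the factors are $1+O(p^{-1-1/(n-3)})$. ∎

**Proposition 6.2.** *For every admissible height,*
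$$\#\{x\in U(\mathbf Q):H(x)\le B\}\sim\alpha_n\tau_H\,B(\log B)^{n-1}.$$

*Proof.* For $R\ge1$, define $\Omega^R$ by the conditions $\lambda_\infty\le R$ and $\sum_{D_S\text{ deep}}\lambda_{S,p}\le R$ for all $p$. Proposition 5.2 applies to this set, and $\tau(\Omega^R)\to\tau_H$ as $R\to\infty$, by the proof of Lemma 6.1.

A rational point outside $\Omega^R$ satisfies $(1+g)W_1>R$. Since $H\gg H_0$, Proposition 4.3 shows that there are $O(R^{-1}B(\log B)^{n-1})$ such points with $H\le B$, uniformly in $R$. Let $B\to\infty$ and then $R\to\infty$. ∎

### 6.2. The exponents and the constant $\alpha_n$

Kapranov's birational morphism $X\to(\mathbf P^1)^n/\!/\mathrm{PGL}_2$ contracts the deep divisors [Ka]. Hence $E=K+L$ is rigid, and the predicted exponent of $B$ for $L$ is $1$. In this situation the formula of [BT] is $\alpha\beta\tau_HB(\log B)^{b-1}$, where
$$b=\operatorname{rk}\operatorname{Pic}Y,\qquad\beta=\#H^1(\mathbf Q,\operatorname{Pic}\overline Y),\qquad\alpha=\frac1{(b-1)!}\int_{\operatorname{Eff}(Y)^\vee}e^{-\langle L,y\rangle}dy.$$
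The measure $dy$ is normalised by the lattice dual to $\operatorname{Pic}Y$.

The locus where three coordinates coincide has codimension $2$ in $(\mathbf P^1)^n$. Therefore
$$\operatorname{Pic}Y=\{m\in\mathbf Z^n:m_1+\dots+m_n\text{ even}\},$$
with trivial Galois action. So $b=n$ and $\beta=1$.

The divisor $D_{\{j,k\}}$ has class $e_j+e_k$, and $L$ has class $(2,\dots,2)$. The determinants $[jk]$ generate the ring of $\mathrm{SL}_2$-invariants, so the classes $e_j+e_k$ generate the effective cone. The dual cone is thus $\{\zeta_j+\zeta_k\ge0\text{ for }j\ne k\}$, which is the union of the $n$ permuted copies of $\mathcal C_1$. The dual lattice has covolume $1/2$. By (17), $\alpha=\alpha_n$.

In particular $\alpha_5=1/144$, the known value for the quintic del Pezzo surface.

### 6.3. Conclusion

Let $2/(n-1)<c\le1$ and $a=2/((n-1)c-2)$. For $|S|=s$, the coefficient of $D_S$ in $a(K+cD)$ is
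$$\frac2{n-1}\Big(1+\frac{(s-2)(n-s-2)}{(n-1)c-2}\Big).$$
This is at least $A_n(s)$, with equality when $s=2$ or $s=n-2$. So if $H$ is a height attached to $K+cD$, then $H^a$ is admissible. Applying Proposition 6.2 to $H^a$ gives our main result.

**Theorem 6.3.** *Let $n\ge5$, and let $c$ be rational with $2/(n-1)<c\le1$. Let $H$ be the height on $\overline M_{0,n}$ given by any adelic metric on $K+cD$, and put $a=2/((n-1)c-2)$. Then, as $B\to\infty$,*
$$\#\{x\in M_{0,n}(\mathbf Q):H(x)\le B\}\sim\frac{a^{n-1}\,\tau_{H^a}}{2^{n-2}(n-2)\,(n-2)!}\;B^a(\log B)^{n-1}.$$
*The exponents are those conjectured by Batyrev and Manin, and the constant is that of Peyre and of Batyrev and Tschinkel.*
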